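\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\wt}{wt}

\title{Invariant jet differentials are not finitely generated}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Let $J_k\to X$ be the Green--Griffiths bundle \cite{gg} of $k$-jets of
holomorphic curves in a complex manifold $X$ of dimension $n$. Changes of
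parameter act on its fibres through the non-reductive group
$\GG_k=\UU_k\rtimes\CC^*$. The unipotent radical consists of the substitutions
$t\mapsto t+\alpha_2t^2+\dots+\alpha_kt^k$, and in terms of Taylor coefficients
it is the matrix group
\[
\UU_k=\left\{\begin{pmatrix}
1&\alpha_2&\alpha_3&\cdots&\alpha_k\\
0&1&2\alpha_2&\cdots&2\alpha_{k-1}+\cdots\\
0&0&1&\cdots&3\alpha_{k-2}+\cdots\\
\vdots&&&\ddots&\vdots\\
0&0&0&\cdots&1
\end{pmatrix}\right\}\subset\SL(k).
\]
Demailly \cite{dem} brought the algebra $E_k^n=\calo((J_k)_x)^{\UU_k}$ of
invariant jet differentials into the study of Kobayashi hyperbolicity. It is now
called the Demailly--Semple algebra, and a basic question is whether it is
finitely generated. The answer is yes for $k\le2$, for $k=n=3$ by work of
Rousseau \cite{rousseau}, and for $k=n=4$ and $(k,n)=(5,2)$ by work of Merker
\cite{merker}.

The main result announced by B\'erczi and Kirwan in \cite{bk} is a positive
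answer in general. It consists of three statements, each deduced from the one
before.
\begin{enumerate}
\item[(A)] For $k\ge4$, a certain explicit affine embedding of $\SL(k)/\UU_k$
has boundary of codimension at least two \cite[Theorem 6.2]{bk}.
\item[(B)] For $k\ge2$, the algebra $\calo(\SL(k))^{\UU_k}$ is finitely
generated; that is, $\UU_k$ is a Grosshans subgroup of $\SL(k)$
\cite[Corollary 6.3]{bk}.
\item[(C)] The algebra $E_k^n$ is finitely generated for all $k$ and $n$
\cite[Theorem 7.2]{bk}.
\end{enumerate}
These statements admit no proof, simpler or otherwise, because \emph{all three
are false}. We will show that (A) fails for every $k\ge4$, that (B) fails for
every $k\ge7$, and that (C) fails whenever $k\ge8$ and $n\ge2$. The analogues
for jets of maps $\CC^p\to X$, conjectured in \cite[\S9]{bk}, fail for every
$p$. We do not decide (B) for $k=5,6$.

The counterexample to (C) is elementary. We restrict invariants to plane curves
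$a_1t+a_2t^2+a_3t^3$ and write $w_{ij}=\det(a_i,a_j)$. Each of the polynomials
\[
(3w_{13}^2-4w_{12}w_{23})^2\,w_{23}^{\,d},\qquad d=0,1,2,\dots,
\]
turns out to be the restriction of an invariant of order $8$, whereas no
positive power of $w_{23}$ is the restriction of an invariant of any order.
Together these facts exclude finite generation. The computations involved can
be checked by hand.

This way of disproving finite generation, by an infinite family of invariants
and a missing pure power, comes from the counterexamples to Hilbert's fourteenth
problem of Roberts \cite{roberts} and of Daigle and Freudenburg \cite{df}. We
obtain our invariants by cancelling poles in a localization, which is also the
principle of Merker's algorithm \cite{merker}. The geometric model that guided
us is Zariski's nef and big divisor with no base-point-free multiple
\cite{zariski}. For another recent linear counterexample governed by a nef
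divisor, see Tevelev \cite{tevelev}. The later theorems of
\cite{bk2,bdhk}, which give finite generation after a linearization has been
twisted by a well-adapted character, concern different algebras and are not
contradicted here.

The paper is arranged in the following way. In \S2 we fix notation for jets. In
\S3 we recall some invariant theory, state the main theorems and prove two
lemmas for constructing invariants. Cubic curves are used in \S4 to reduce the
failure of (C) to the existence of the family above, which is constructed in
\S5. The same method is applied in \S6 to jets of order seven. Statement (A) is
disproved directly in \S7, and \S8 treats the case $p>1$.

\section{Jets of curves and their invariants}

Put $A_k=t\,\CC[t]/(t^{k+1})$, and write $[t^j]g$ for the coefficient of $t^j$
in $g$. Local coordinates centred at $x\in X$ identify $(J_k)_x$ with
\[
J_k(1,n)=A_k\otimes\CC^n=\{f=a_1t+\dots+a_kt^k: a_i\in\CC^n\}.
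\]
An element $\vp\in\UU_k$ acts by $f\mapsto f\circ\vp$. This multiplies the
$n\times k$ matrix $(a_1,\dots,a_k)$ on the right by the matrix displayed in
\S1.

The algebra $E_k^n=\calo(J_k(1,n))^{\UU_k}$ is preserved by $\GL(n)$. It is
also preserved by the rescalings of $t$, since they normalize $\UU_k$. Hence it
is bigraded by the ordinary degree $\deg$ and by the weight $\wt$, where the
coordinates of $a_i$ have weight $i$.

If $k\ge k'$ and $n\ge n'$, then truncation of jets and projection to
$\CC^{n'}$ give an inclusion $E_{k'}^{n'}\subset E_k^n$. In particular,
restriction to curves in $\CC^{n'}$ is a surjection $E_k^n\to E_k^{n'}$.

Let $F\in E_k^n$ and $\xi\in t^2\CC[[t]]$. Differentiating the identity
$F(f(t+\lambda\xi(t)))=F(f)$ at $\lambda=0$ gives
\begin{equation}\label{infinitesimal}
\frac{d}{d\lambda}\Big|_{\lambda=0}F(f+\lambda\,\xi f')=0,
\end{equation}
where $\xi f'$ is taken modulo $t^{k+1}$.

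\section{Invariant theory}

We use three classical results, for which see \cite{grosshans,pv}.
\begin{itemize}
\item \emph{Hilbert's theorem.} If a reductive group acts rationally on a
finitely generated complex algebra, then the subalgebra of invariants is
finitely generated.
\item \emph{The first fundamental theorem for $\SL(2)$.} The polynomial
invariants of vectors $a_i\in\CC^2$ are generated by the determinants
$\det(a_i,a_j)$.
\item \emph{The transfer principle.} If $H$ is a closed subgroup of a reductive
group $G$ and $Y$ is an affine $G$-variety, then
$\calo(Y)^H\cong(\calo(Y)\otimes\calo(G)^H)^G$. So $\calo(Y)^H$ is finitely
generated whenever $\calo(G)^H$ is.
\end{itemize}
Our main results are the following.

\begin{theorem}\label{main}
If $k\ge8$ and $n\ge2$, then $E_k^n$ is not finitely generated.
\end{theorem}

\begin{theorem}\label{seven}
The algebra $\calo(A_7\oplus A_7^*)^{\UU_7}$ is not finitely generated.
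\end{theorem}

\begin{corollary}
If $k\ge7$, then $\UU_k$ is not a Grosshans subgroup of $\SL(k)$. Moreover
$E_7^n$ is not finitely generated for $n\ge7$.
\end{corollary}

\begin{proof}
The actions in the two theorems extend to $\SL(k)$, so the first assertion
follows from the transfer principle. Suppose that $E_7^n$ is finitely generated
for some $n\ge7$. Then so are its quotient $E_7^7$ and the localization
$E_7^7[1/\det]=\calo(\GL(7))^{\UU_7}$. Rescaling the first row gives a
$\UU_7$-equivariant retraction $\GL(7)\to\SL(7)$, so this localization maps
onto $\calo(\SL(7))^{\UU_7}$. This contradicts the first assertion.
\end{proof}

Both theorems rest on the two lemmas below. The first says that poles can be
detected on a slice.

\begin{lemma}\label{slice}
Let a group $H$ act linearly on a vector space $Y$, and let $w\in\calo(Y)$ be
an irreducible semi-invariant. Let $\iota:\CC\times\CC^r\to Y$ be a polynomial
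map such that $w(\iota(\e,b))=\e$ and $H\cdot\iota(\{0\}\times\CC^r)$ is dense
in $\{w=0\}$. If $F\in\calo(Y)[1/w]$ is a semi-invariant and $F\circ\iota$ is a
polynomial, then $F$ is a polynomial.
\end{lemma}

\begin{proof}
Otherwise $F=P/w^N$ with $N\ge1$ and $P$ a polynomial not divisible by $w$. The
function $P\circ\iota=\e^N(F\circ\iota)$ vanishes at $\e=0$. Since $P$ is a
semi-invariant, it vanishes on a dense subset of $\{w=0\}$. Hence $w$ divides
$P$, a contradiction.
\end{proof}

The second lemma turns finitely many cancellations of poles into infinitely
many. Let $I$ be a finite set of positive integers containing $1$, and put
\[
B=\CC[[\zeta_i:i\in I]],\qquad \fa=(\zeta_i:i\in I,\ i\ne1)\subset B.
\]
Let $B_{\ge e}$ be the ideal generated by the monomials $\prod\zeta_i^{n_i}$
with $\sum in_i\ge e$; thus $B_{\ge e}=B$ for $e\le0$. If a polynomial $g$ lies
in $B_{\ge e}$ with $e\ge0$, then the substitution $\zeta_i=b_i\e^i$ makes $g$
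divisible by $\e^e$.

\begin{lemma}\label{lifting}
Let $z=\alpha+\beta\zeta_1$ with $\alpha,\beta\in\CC^*$. Let $T_m\subset B$,
for $m\ge0$, be linear subspaces with $T_mT_{m'}\subset T_{m+m'}$. Assume that
\begin{enumerate}
\item[(i)] for $m=1,2,3$, some element of $T_m$ is congruent to $1-2mz$ modulo
$\fa$;
\item[(ii)] the ideal $\fa$ is generated by elements
$F_j\in T_{m_j}\cap B_{\ge m_j}$, where $m_j\ge1$.
\end{enumerate}
Then for every $m\ge2$ there exists
\[
g_m\in T_m\cap B_{\ge m-2}\quad\text{with}\quad
g_m\equiv z^2\zeta_1^{m-2}\pmod{\fa}.
\]
\end{lemma}

\begin{proof}
Let $\overline T_m$ be the image of $T_m$ in $B/\fa=\CC[[\zeta_1]]$. Let $P_d$
be the space of polynomials of degree at most $d$ in $z$, or equivalently in
$\zeta_1$. We first check that
\begin{equation}\label{conductor}
z^2P_{m-2}\subset\overline T_m\qquad(m\ge2).
\end{equation}
By (i), $\overline T_2$ contains $(1-2z)^2-(1-4z)=4z^2$. Also $\overline T_3$
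contains $(1-2z)(1-4z)-(1-6z)=8z^2$ and $z^2(1-2z)$. For $m\ge4$, induction
shows that $\overline T_m$ contains
\[
z^2\big((1-2z)P_{m-3}+(1-4z)P_{m-4}\big)=z^2P_{m-2}.
\]
This proves \eqref{conductor}. Since $z$ is a unit, it follows that
\begin{equation}\label{span}
B=T_m+\fa+B_{\ge m-1}\qquad(m\ge2).
\end{equation}

Set $T_m=0$ for $m<0$. We claim that, for all integers $m$,
\begin{equation}\label{claim}
\fa\subset(T_m\cap\fa)+B_{\ge m-1}\qquad\text{and}\qquad B=T_m+B_{\ge m-1}.
\end{equation}
Both statements are trivial for $m\le1$. For $m\ge2$, induction gives
\[
F_jB=F_jT_{m-m_j}+F_jB_{\ge m-m_j-1}\subset(T_m\cap\fa)+B_{\ge m-1}.
\]
Summing over $j$ proves the first statement, and \eqref{span} then gives the
second.

By \eqref{conductor} there is $g\in T_m$ with $g-z^2\zeta_1^{m-2}\in\fa$. By
\eqref{claim} this difference equals $g'+g''$ with $g'\in T_m\cap\fa$ and
$g''\in B_{\ge m-1}$. The element $g_m=g-g'=z^2\zeta_1^{m-2}+g''$ has the
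required properties.
\end{proof}

\section{Restriction to cubic curves}

Let $k\ge3$ and $n\ge2$, and regard $\CC^2$ as a coordinate plane in $\CC^n$.
We will test invariants on the linear subspace
\[
C=\{a_1t+a_2t^2+a_3t^3:a_i\in\CC^2\}\subset J_k(1,n).
\]
For plane curves we write
\[
w_{ij}=\det(a_i,a_j),\qquad \Delta=3w_{13}^2-4w_{12}w_{23}.
\]

The subspace $C$ is not preserved by $\UU_k$ when $k>3$. However, the orbit
through a cuspidal cubic has a tangent direction inside $C$, no matter how large
$k$ is. This gives the following obstruction, which is in the spirit of
Demailly's description of singular jets as a base locus \cite[\S6]{dem}.

\begin{lemma}\label{obstruction}
If $d\ge1$, then no element of $E_k^n$ restricts to $w_{23}^d$ on $C$.
\end{lemma}

\begin{proof}
Take
\[
f=\Big(t-\frac{t^2}2,\ \frac{t^2}2-\frac{t^3}3\Big),\qquad
\xi=\frac{t^2}{1-t}.
\]
Then $f'=(1-t)(1,t)$, so $\xi f'=(t^2,t^3)$. The line $f+\lambda\xi f'$
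therefore lies in $C$, and on it $w_{23}=(\lambda-\frac12)(\lambda-\frac13)$.
The derivative of $w_{23}^d$ at $\lambda=0$ is $-5d/6^d\ne0$, so
\eqref{infinitesimal} cannot hold.
\end{proof}

In the opposite direction, we will prove in \S5:

\begin{prop}\label{existence}
For every $d\ge0$, some element of $E_8^2$ restricts to $\Delta^2w_{23}^d$ on
$C$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{existence}]
Let $\overline E$ be the image of $E_k^n$ in $\calo(C)$, and let
\[
R=\overline E^{\,\SL(2)}\subset\calo(C)^{\SL(2)}=\CC[w_{12},w_{13},w_{23}].
\]
If $E_k^n$ is finitely generated, then so is $R$, by Hilbert's theorem.

The algebra $R$ inherits the bigrading of $E_k^n$, so it is graded by
$\delta=\frac52\deg-\wt$. We have
\[
\delta(w_{12})=2,\qquad\delta(w_{13})=1,\qquad\delta(w_{23})=0.
\]
Thus $R=\bigoplus_{\delta\ge0}R_\delta$, and $R_0$ is spanned by the powers of
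$w_{23}$ that it contains. Lemma \ref{obstruction} gives $R_0=\CC$. If $R$ were
finitely generated, every $R_\delta$ would therefore be finite-dimensional. But
$E_8^2\subset E_k^n$, so $R_4$ contains the linearly independent elements
$\Delta^2w_{23}^d$ for all $d\ge0$.
\end{proof}

\section{A construction via residues}

This section proves Proposition \ref{existence}; throughout, $k=8$ and $n=2$.
We write down five invariants with poles along $w_{12}=0$, evaluate them on a
slice, and remove the poles using Lemmas \ref{slice} and \ref{lifting}.

When $w_{12}\ne0$ we can write $f=x(t)a_1+y(t)a_2$, where $x=t+O(t^3)$ and
$y=t^2+O(t^3)$. Let $\tau=t+O(t^2)$ be the square root of $y$, and define
\begin{equation}\label{residue}
r_j=\Res_{t=0}\frac{dx}{\tau^{j+1}}
=[t^j]\;x'(t)\Big(\frac{y(t)}{t^2}\Big)^{-(j+1)/2},\qquad 2\le j\le6.
\end{equation}

\begin{lemma}
Each $r_j$ lies in $\calo(J_8(1,2))[1/w_{12}]$ and is invariant under
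$\GL(2)\times\UU_8$. The value of \eqref{residue} is unchanged when a constant
multiple of $y$ is added to $x$.
\end{lemma}

\begin{proof}
The second expression in \eqref{residue} is a polynomial in the coefficients of
$x$ and $y$ up to $t^8$. These coefficients are $\GL(2)$-invariant regular
functions on $\{w_{12}\ne0\}$. The last assertion holds because
$dy/\tau^{j+1}=2\,d\tau/\tau^j$ has no residue for $j\ge2$. Finally,
$\vp=t+\alpha_2t^2+\cdots$ replaces $(x,y,\tau)$ by
$(x-\alpha_2y,\,y,\,\tau)\circ\vp$, and residues do not depend on the choice of
parameter.
\end{proof}

For $b=(b_1,b_3,b_4,b_5)\in\CC^4$ let
\[
\iota(\e,b)=\Big(t+\frac{b_1}2t^2+\frac{b_3}4t^4+\frac{b_4}5t^5+\frac{b_5}6t^6,\
\ \e t^2+t^3\Big).
\]

\begin{lemma}
The hypotheses of Lemma \ref{slice} hold for $\iota$, with
$H=\GL(2)\times\UU_8$ and $w=w_{12}$.
\end{lemma}

\begin{proof}
The determinant $w_{12}$ is an irreducible semi-invariant, and
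$w_{12}\circ\iota=\e$. Let $f=(f_1,f_2)$ satisfy $w_{12}=0$ and $w_{13}\ne0$.
Using $\GL(2)$ we may assume that $f_1=t+O(t^2)$ and $f_2=t^3+O(t^4)$. Taking
the cube root of $f_2$ as parameter, we may assume that $f_2=t^3$. Subtracting a
multiple of $f_2$ removes the term in $t^3$ from $f_1$. A substitution
$t\mapsto t+\alpha_7t^7+\alpha_8t^8$ fixes $t^3$ modulo $t^9$, and it can be
chosen to remove the terms in $t^7$ and $t^8$ from $f_1$. Now $f=\iota(0,b)$ for
some $b$.
\end{proof}

On the slice we have $y=t^2(1+t/\e)$, and $x$ differs from $f_1$ by a multiple
of $y$. Put $\zeta_i=b_i\e^i$ for $i\in I=\{1,3,4,5\}$. Then \eqref{residue}
becomes
\[
\e^j\,(r_j\circ\iota)=\binom{-(j+1)/2}{j}
+\sum_{i\in I,\ i\le j}\binom{-(j+1)/2}{j-i}\zeta_i .
\]
For $j=2,\dots,6$ the right-hand sides are
\begin{gather*}
\tfrac{15}8-\tfrac32\zeta_1,\qquad
-4+3\zeta_1+\zeta_3,\qquad
\tfrac{1155}{128}-\tfrac{105}{16}\zeta_1-\tfrac52\zeta_3+\zeta_4,\\
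-21+15\zeta_1+6\zeta_3-3\zeta_4+\zeta_5,\qquad
\tfrac{51051}{1024}-\tfrac{9009}{256}\zeta_1-\tfrac{231}{16}\zeta_3
+\tfrac{63}8\zeta_4-\tfrac72\zeta_5 .
\end{gather*}
We normalize by setting
\[
(s_2,\dots,s_6)=\big(-\tfrac83r_2,\ 2r_3,\ -\tfrac{128}{105}r_4,\
\tfrac23r_5,\ -\tfrac{1024}{3003}r_6\big),\qquad
\s_j=\e^j\,(s_j\circ\iota),
\]
and
\[
z=3-2\zeta_1,\qquad\eta_3=\tfrac2{273}\zeta_3,\qquad
\eta_4=-\tfrac2{15015}\zeta_4,\qquad\eta_5=\tfrac2{429}\zeta_5 .
\]
The result is
\begin{equation}\label{sigmas}
\begin{aligned}
\s_2&=1-2z,\\
\s_3&=1-3z+273\eta_3,\\
\s_4&=1-4z+416\eta_3+9152\eta_4,\\
\s_5&=1-5z+546\eta_3+15015\eta_4+143\eta_5,\\
\s_6&=1-6z+672\eta_3+20160\eta_4+256\eta_5 .
\end{aligned}
\end{equation}
Let $T_m\subset B=\CC[[\zeta_1,\zeta_3,\zeta_4,\zeta_5]]$ be the span of the
products $\s_{j_1}\cdots\s_{j_l}$, of any length $l$, with $j_1+\dots+j_l=2m$.

\begin{lemma}
These spaces $T_m$ satisfy the hypotheses of Lemma \ref{lifting}.
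\end{lemma}

\begin{proof}
We have $\s_j\equiv1-jz$ modulo $\fa=(\eta_3,\eta_4,\eta_5)$. So
$\s_2,\s_4,\s_6$ give (i). For (ii), consider
\begin{align*}
G_3&=\s_6+8\s_3^2-9\s_2\s_4\in T_3,\\
G_4&=\s_2\s_6-4\s_3\s_5+3\s_4^2\in T_4,\\
G_5&=\s_5^2+2\s_2\s_3\s_5-12\s_2\s_4^2+9\s_3^2\s_4\in T_5 .
\end{align*}
All three vanish under the substitution $\s_j=1-jz$, so they lie in $\fa$.

At the origin $(\s_2,\dots,\s_6)=(-5,-8,-11,-14,-17)$. Applying the chain rule
through $\s_3,\dots,\s_6$ and using \eqref{sigmas}, we find that the Jacobian
matrix $\partial(G_3,G_4,G_5)/\partial(\eta_3,\eta_4,\eta_5)$ at the origin is
\[
\begin{pmatrix}-128&45&0&1\\56&-66&32&-5\\1724&-744&52&0\end{pmatrix}
\begin{pmatrix}273&0&0\\416&9152&0\\546&15015&143\\672&20160&256\end{pmatrix}.
\]
Modulo $5$ this product equals
\[
\begin{pmatrix}3&0&1\\4&3&1\\0&2&1\end{pmatrix},
\]
with leading principal minors $3,4,1$. Hence all three leading principal minors
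of the Jacobian matrix are nonzero. By the third of them and Nakayama's lemma,
$G_3,G_4,G_5$ generate $\fa$.

It remains to adjust these generators so that they lie in $B_{\ge3}$,
$B_{\ge4}$ and $B_{\ge5}$. The only monomials in $\fa$ outside $B_{\ge5}$ are
$\zeta_3$, $\zeta_4$ and $\zeta_1\zeta_3$, and only $\zeta_3$ lies outside
$B_{\ge4}$.

Take $F_3=G_3\in T_3\cap B_{\ge3}$. Its coefficient of $\zeta_3$ is nonzero, by
the first minor. Since $\s_2$ is a unit, there is a constant $c$ such that
$F_4=G_4-c\s_2F_3$ has no term in $\zeta_3$. Then $F_4\in T_4\cap B_{\ge4}$, and
its coefficient of $\zeta_4$ is nonzero, by the second minor. Next observe that
\[
11\s_2^2+25\s_4\equiv-240\zeta_1\pmod{B_{\ge2}}.
\]
We can therefore remove the terms in $\zeta_3$, $\zeta_4$ and $\zeta_1\zeta_3$
from $G_5$, in that order, by subtracting constant multiples of
\[
\s_2^2F_3,\qquad \s_2F_4,\qquad(11\s_2^2+25\s_4)F_3,
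\]
all of which belong to $T_5$. This gives $F_5\in T_5\cap B_{\ge5}$, and
$(F_3,F_4,F_5)=(G_3,G_4,G_5)=\fa$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{existence}]
Let $m=d+2$ and take $g_m$ from Lemma \ref{lifting}. Write
$g_m=Q(\s_2,\dots,\s_6)$, where $Q$ is weighted homogeneous of degree $2m$ for
the weights $2,\dots,6$. Put
\[
F=w_{12}^{m+2}\,Q(s_2,\dots,s_6).
\]
This function is $\UU_8$-invariant and transforms under $\GL(2)$ by
$\det^{m+2}$. On the slice,
\[
F\circ\iota=\e^{2-m}\,g_m(b_1\e,\,b_3\e^3,\,b_4\e^4,\,b_5\e^5),
\]
which is a polynomial because $g_m\in B_{\ge m-2}$. By Lemma \ref{slice},
$F\in E_8^2$.

Now set $b_3=b_4=b_5=0$. The curves $\iota(\e,b)$ are then exactly the elements
of $C$ with $a_1=(1,0)$ and $a_3=(0,1)$. On them
\[
w_{12}=\e,\qquad w_{13}=1,\qquad w_{23}=b_1/2,\qquad\Delta=3-2b_1\e=z,
\]
and so $F=z^2b_1^{d}=2^d\Delta^2w_{23}^d$. Both $F$ and $\Delta^2w_{23}^d$
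transform by $\det^{d+4}$, and the $\GL(2)$-translates of these curves are dense
in $C$. Hence $2^{-d}F$ restricts to $\Delta^2w_{23}^d$ on all of $C$.
\end{proof}

Theorem \ref{main} is now proved.

\section{Jets of order seven}

In this section we prove Theorem \ref{seven} by the same method. Write a point
of $Y=A_7\oplus A_7^*$ as $(f,\omega)$, with coordinates
\[
a_i=[t^i]f\quad(1\le i\le7),\qquad b_i=\omega(t^{7-i})\quad(0\le i\le6).
\]
An element $\vp\in\UU_7$ sends $f$ to $f\circ\vp$ and $\omega$ to the functional
$g\mapsto\omega(g\circ\vp^{-1})$. The algebra $\calo(Y)^{\UU_7}$ is graded by
the degree in $f$, the degree in $\omega$, and the weight, where $\wt a_i=i$ and
$\wt b_i=i-7$. It contains $a_1$ and $b_0$. The place of the cubic curves is
taken by the subspace $C'\subset Y$ on which all coordinates other than
$a_1,a_2,b_0,b_1$ vanish.

\begin{lemma}\label{obstruction7}
If $d\ge1$, then no element of $\calo(Y)^{\UU_7}$ restricts to $(a_2b_1)^d$ on
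$C'$.
\end{lemma}

\begin{proof}
Take $f=t-t^2/2$ and $\omega(g)=[t^7](1-t)g$. This is a point of $C'$ with
$(a_2,b_1)=(-\frac12,-1)$. The tangent vector to its orbit defined by
$\xi=t^2/(1-t)$ has components
\[
\xi f'=t^2\qquad\text{and}\qquad g\mapsto-\omega(\xi g')=-6\,[t^6]g .
\]
This vector lies in $C'$ and has $(a_2,b_1)=(1,-6)$. At our point $a_2b_1$ has
value $\frac12$, and its derivative along this vector is $2$. So the derivative
of $(a_2b_1)^d$ is nonzero, whereas that of an invariant vanishes.
\end{proof}

\begin{prop}\label{existence7}
For every $d\ge0$, some element of $\calo(Y)^{\UU_7}$ restricts on $C'$ to
\[
(a_2b_0)^2(2a_2b_0-a_1b_1)^2(a_2b_1)^d .
\]
\end{prop}

\begin{proof}
The functions $c_l=\omega\big((f/a_1)^{7-l}\big)$, for $0\le l\le6$, are
$\UU_7$-invariant elements of $\calo(Y)[1/a_1]$. They have degree $0$ in $f$ and
degree $1$ in $\omega$.

Let $\iota(\e,b_1,\dots,b_5)$ be the point with $f=\e t+t^2$, $b_0=1$ and
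$b_6=0$. Lemma \ref{slice} applies with $w=a_1$ and $H=(\CC^*)^2\times\UU_7$,
where the torus rescales $f$ and $\omega$. Indeed, if $a_1=0$ and $a_2b_0\ne0$,
then by rescaling and taking a square root of $f$ as parameter we reach $f=t^2$
and $b_0=1$. A substitution $t\mapsto t+\alpha_7t^7$ preserves these conditions
and changes $b_6$ by $-\alpha_7$.

Put $\zeta_i=b_i\e^i$ for $i\in I=\{1,\dots,5\}$, and
$\gamma_l=\e^l\,(c_l\circ\iota)$. Expanding $t^{7-l}(1+t/\e)^{7-l}$ gives
\begin{gather*}
\gamma_0=1,\qquad\gamma_1=6+\zeta_1,\qquad\gamma_2=10+5\zeta_1+\zeta_2,\\
\gamma_3=4+6\zeta_1+4\zeta_2+\zeta_3,\qquad
\gamma_4=\zeta_1+3\zeta_2+3\zeta_3+\zeta_4,\\
\gamma_5=\zeta_3+2\zeta_4+\zeta_5,\qquad\gamma_6=\zeta_5 .
\end{gather*}
Let $T_m\subset B=\CC[[\zeta_1,\dots,\zeta_5]]$ be the span of the products
$\gamma_{l_1}\cdots\gamma_{l_m}$ of exactly $m$ factors with
$l_1+\dots+l_m=2m$. Set
\[
z=\frac{2-\zeta_1}8,\qquad
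(\s_0,\dots,\s_4)=\Big(\gamma_0,\frac{\gamma_1}8,\frac{\gamma_2}{20},
\frac{\gamma_3}{16},\frac{\gamma_4}2\Big).
\]
Once again $\s_l\equiv1-lz$ modulo $\fa$. So the elements $\s_2$, $\s_0\s_4$ and
$\s_0(9\s_2\s_4-8\s_3^2)$ give hypothesis (i) of Lemma \ref{lifting}. For (ii),
take
\begin{align*}
F_1&=\s_0\s_4-4\s_1\s_3+3\s_2^2\in T_2,\\
F_2&=10\s_0\s_2\s_4+14\s_1\s_2\s_3-6\s_2^3-9\s_0\s_3^2-9\s_1^2\s_4\in T_3,\\
F_3&=\gamma_0\gamma_1\gamma_5\in T_3,\qquad F_4=\gamma_0^2\gamma_6\in T_3 .
\end{align*}
The first two are built from the classical invariants of a binary quartic, and
they vanish under the substitution $\s_l=1-lz$. Thus all four lie in $\fa$. At
the origin $(\s_0,\dots,\s_4)=(1,\frac34,\frac12,\frac14,0)$, and the linear
parts of $F_1,\dots,F_4$ are
\[
\tfrac9{10}\zeta_2+\tfrac{21}{16}\zeta_3+\tfrac12\zeta_4,\qquad
-\tfrac1{64}(3\zeta_3+2\zeta_4),\qquad
6(\zeta_3+2\zeta_4+\zeta_5),\qquad\zeta_5 .
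\]
These are linearly independent, so the $F_j$ generate $\fa$. We have
$F_1\in\fa\subset B_{\ge2}$. The other three have no term in $\zeta_2$, so they
lie in $B_{\ge3}$. This proves (ii).

Let $m=d+2$, and write the element given by Lemma \ref{lifting} as
$g_m=Q(\gamma_0,\dots,\gamma_6)$. Here $Q$ is homogeneous of degree $m$, and of
weighted degree $2m$ for the weights $0,\dots,6$. The invariant
\[
F=b_0^2\,a_1^{m+2}\,Q(c_0,\dots,c_6)
\]
satisfies $F\circ\iota=\e^{2-m}g_m$, so it is a polynomial by Lemma \ref{slice}.
At the points of $C'$ with $a_2=b_0=1$ it equals
$z^2b_1^d=\frac1{64}(2-a_1b_1)^2b_1^d$. Since $F$ has degree $d+4$ in each of
$f$ and $\omega$, the invariant $64F$ has the required restriction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{seven}]
Inside the image of $\calo(Y)^{\UU_7}$ in $\calo(C')$, let $R$ be the subalgebra
fixed by the $\CC^*$-action $(f,\omega)\mapsto(\lambda f,\lambda^{-1}\omega)$.
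If $\calo(Y)^{\UU_7}$ is finitely generated, then so is $R$. Grade $R$ by
$\delta=2\deg_f-6\deg_\omega-\wt$, so that
\[
\delta(a_1)=\delta(b_0)=1,\qquad\delta(a_2)=\delta(b_1)=0 .
\]
Then $R_0=\CC$ by Lemma \ref{obstruction7}, while $R_4$ is infinite-dimensional
by Proposition \ref{existence7}. So $R$ is not finitely generated.
\end{proof}

\section{The boundary of $\SL(k)/\UU_k$}

We turn to statement (A). Let $e_1,\dots,e_k$ be the standard basis of $\CC^k$,
and let
\[
p_k=\bigwedge_{i=1}^k\ \sum_{i_1+\dots+i_l=i}e_{i_1}\cdots e_{i_l}
\ \in\ \wedge^k\big(\Sym^{\le k}\CC^k\big),\qquad v=p_k\otimes e_1^{\otimes K}.
\]
The assertion in \cite[Lemma 6.1 and Theorem 6.2]{bk} is that, for $k\ge4$ and
$K=M\binom{k+1}2+1$ with $M$ large, the stabilizer of $v$ in $\SL(k)$ is $\UU_k$
and the orbit of $v$ has boundary of codimension at least two in its closure.
The next proposition, which is independent of \S\S3--6, shows that the two parts
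of this assertion are incompatible.

\begin{prop}
Let $k\ge3$ and $K>\binom{k+1}2$, and suppose that $v$ has stabilizer $\UU_k$.
Then the boundary of the orbit $\SL(k)v$ has codimension one in its closure.
\end{prop}

\begin{proof}
Let $Z$ be the closure, and suppose that the boundary has no component of
codimension one. Then every regular function on the orbit extends to the
normalization of $Z$. Such a function is integral over $\calo(Z)$, and so it is
bounded on every subset of the orbit that is bounded in the ambient vector
space.

The upper left $2\times2$ minor is invariant under right multiplication by
$\UU_k$, so it defines a regular function on the orbit. Consider
\[
g_\lambda=\mathrm{diag}(\lambda,\lambda^{-2},\lambda,1,\dots,1)\in\SL(k).
\]
The vector $e_2$ occurs at most $i/2$ times in each monomial of the $i$th factor
of $p_k$. Hence $g_\lambda p_k=O\big(|\lambda|^{-\binom{k+1}2}\big)$ and
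$g_\lambda v\to0$ as $\lambda\to0$. But the minor of $g_\lambda$ is
$\lambda^{-1}$, which is unbounded.
\end{proof}

\section{Generalized Demailly--Semple algebras}

Let $J_k(p,n)$ be the space of $k$-jets of maps $(\CC^p,0)\to(\CC^n,0)$. Let
$\GG'_{k,p}$ be the group of $k$-jets of biholomorphisms of $(\CC^p,0)$ whose
Jacobian determinant at $0$ is $1$. It acts on $J_k(p,n)=J_k(p,1)\otimes\CC^n$
as a subgroup of $\SL(N)$, where $N=\dim J_k(p,1)$. Write
$E_{k,p}^n=\calo(J_k(p,n))^{\GG'_{k,p}}$.

\begin{theorem}\label{general}
If $p\ge1$, $k\ge8$ and $n\ge p+1$, then neither $E_{k,p}^n$ nor
$\calo(\SL(N))^{\GG'_{k,p}}$ is finitely generated.
\end{theorem}

\begin{proof}
Let $q=n-p+1\ge2$. By Theorem \ref{main} and the transfer principle, it is
enough to show that $E_k^q$ is a quotient of $E_{k,p}^n$. Define
\[
\theta:J_k(1,q)\to J_k(p,n),\qquad\theta(g)=(g(u_1),u_2,\dots,u_p).
\]
For $\vp\in\UU_k$ the map $(\vp(u_1),u_2,\dots,u_p)$ lies in $\GG'_{k,p}$. So
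$\theta^*$ maps $E_{k,p}^n$ into $E_k^q$, and we construct a right inverse.

Write a germ $(\CC^p,0)\to(\CC^n,0)$ as $f=(g,h_2,\dots,h_p)$, where $g$ takes
values in $\CC^q$. Let $\kappa$ be the integral curve, with $\kappa(0)=0$, of
the vector field
\[
D:\ P\longmapsto\det\frac{\partial(P,h_2,\dots,h_p)}{\partial(u_1,\dots,u_p)} .
\]
Let $\pi(f)$ be the $k$-jet of $g\circ\kappa$. Its coefficients $(D^jg)(0)/j!$,
for $j\le k$, are polynomials in the $k$-jet of $f$. Thus
$\pi:J_k(p,n)\to J_k(1,q)$ is a polynomial map, and $\pi\circ\theta$ is the
identity.

Let $\Phi$ be a biholomorphism of $(\CC^p,0)$ whose Jacobian determinant
$J_\Phi$ satisfies $J_\Phi(0)=1$. Let $\tilde D$ and $\tilde\kappa$ be the
vector field and curve attached to $f\circ\Phi$. By the chain rule,
$\tilde D(P\circ\Phi)=J_\Phi\cdot(DP)\circ\Phi$. Hence
$\Phi\circ\tilde\kappa=\kappa\circ\vp$, where $\vp(0)=0$ and
$\vp'=J_\Phi\circ\tilde\kappa$. In particular $\vp'(0)=1$ and
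$\pi(f\circ\Phi)=\pi(f)\circ\vp$. It follows that $\pi^*$ maps $E_k^q$ into
$E_{k,p}^n$, and it is a right inverse of $\theta^*$.
\end{proof}

Theorem \ref{general} disproves, for every $p\ge1$, Conjectures 9.2 and 9.3 of
\cite{bk}, and hence also Conjecture 9.1 there, which implies them.

\end{document}
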